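# Uniform random hypertrees: enumeration and the Cohen–Lenstra law

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the exponential constant in the number of $d$-dimensional hypertrees for every $d\ge2$, and show that only an exponentially small fraction of them are collapsible. We then prove that the Sylow $p$-subgroup of the first homology of a uniformly random 2-dimensional hypertree converges to the Cohen–Lenstra distribution if and only if $p$ is odd. This settles a conjecture of Kahle, Lutz, Newman and Parsons.

## 1. Introduction

Wood [W] proved that cokernels of random integral matrices with independent entries follow the Cohen–Lenstra distribution, and asked to what extent independence is necessary. A central test case comes from topology, where the matrices are sparse and their entries are strongly dependent.

Fix $d\ge2$. Call the $(d+1)$-subsets of $[n]$ *faces* and the $d$-subsets *ridges*. Let $E$ be the set of ridges, and put
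$$m=\binom nd,\quad M=\binom n{d+1},\quad N=\binom{n-1}d,\quad q=n-d,$$
so that $mq=(d+1)M=nN$. A *hypertree over a field $K$* is a set of $N$ faces whose boundaries are linearly independent over $K$. The field is $\mathbb Q$ unless specified. We always include the complete $(d-1)$-skeleton. Then $H_{d-1}(T;\mathbb Z)$ is the finite cokernel of an $N\times N$ matrix with at most $d+1$ nonzero entries in each column.

**Previous results.** Kalai [Ka] proved that $\sum_T|H_{d-1}(T;\mathbb Z)|^2=n^{\binom{n-2}d}$. He placed the unweighted number of hypertrees between $(n/(d+1))^N$ and $(en/(d+1))^N$. Linial and Peled [LP] improved both constants. For $d=2$ they obtained about $0.751$ from below and slightly less than $e/3\approx0.906$ from above. They conjectured that almost no hypertree is collapsible, and asked whether the collapsible fraction is $e^{-\Omega(n^d)}$.

Kahle, Lutz, Newman and Parsons [KLNP, Conjecture 5] conjectured the Cohen–Lenstra law for uniform 2-dimensional hypertrees. Subsequent progress concerns the *determinantal* measure, which weights $T$ by $|H_1(T;\mathbb Z)|^2$ and admits exact formulas. For that measure Mészáros [M1] disproved the law at $p=2$, and the recent preprint [X] proves it for odd $p$. These results do not transfer to the uniform measure, because the weights vary by factors $e^{\Theta(n^2)}$.

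**New results.** Define
$$\alpha=\alpha_d=\min_{L>0}\ e^{L/(d+1)}\,\frac{1-e^{-L}}L .$$
For example, $\alpha_2\approx0.8414$.

**Theorem A.** Fix $d\ge2$ and a field $K$. For large $n$, the number of hypertrees over $K$ lies between $(\alpha n)^N\exp(-Nn^{-1/500})$ and $(\alpha n)^N$.

A hypertree is *collapsible* if all its faces can be removed by repeatedly deleting a ridge that lies in exactly one remaining face, together with that face.

**Theorem B.** For every $d\ge2$, the fraction of hypertrees that are collapsible is $e^{-\Omega(n^d)}$.

**Theorem C.** Let $T$ be a uniformly random 2-dimensional hypertree on $[n]$. For every odd prime $p$ and every finite abelian $p$-group $B$,
$$\lim_{n\to\infty}\mathbb P\big(H_1(T;\mathbb Z)_p\cong B\big)=\frac1{|\mathrm{Aut}\,B|}\prod_{i\ge1}(1-p^{-i}).$$
For $p=2$, convergence to this distribution fails.

We do not identify the limit law at $p=2$.

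**Method.** Mixed volumes bound the number of hypertrees by the volume of a polytope. We parametrize a large part of a closely related polytope by the gradient of a convex function. Its Jacobian leads to random complexes in which the ridges choose faces *independently*. This gives the matching lower bound.

Because the two bounds match, concentration transfers properties of the independent model to the uniform hypertree. In particular, every cocycle is equidistributed or small, in analogy with Wood's division into codes and non-codes. A switching argument excludes small cocycles for odd $p$. Resampling a bounded number of faces then gives Theorem C.

Throughout, $n$ is large and "whp" means with probability $1-o(1)$. Constants $c,C>0$ and implied constants may depend on $d$ and on fixed moduli. We write $\operatorname{avg}$ for a uniform average. Orientations are fixed, and $\delta f(\sigma)=\sum_{e\subset\sigma}[\sigma:e]f(e)$ is the coboundary. The *degree* of a ridge in a complex is the number of faces containing it. A *leaf* is a ridge of degree one.

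## 2. Tools

Write $e\sim e'$ if $e\cup e'$ is a face. Join two independent uniform ridges by a uniform shortest path. It has at most $d$ steps, and by symmetry each step is a uniform adjacent pair. Hence, for $y:E\to\mathbb R$,
$$\operatorname{avg}_{e,e'}|y_e-y_{e'}|\le d\operatorname{avg}_{e\sim e'}|y_e-y_{e'}|.\tag{1}$$

Hypertrees are the bases of a matroid. We use the following theorems about a uniform basis $T$ of any matroid of rank $N$.

* **(F1)** The polynomial $\mathbb E\prod_{\sigma\in T}z_\sigma$ is log-concave on the positive orthant [AOV, BH].
* **(F2)** For any set $A$, the sequence $\mathbb P(|T\cap A|=k)/\binom Nk$ is log-concave without internal zeros [BH]. Hence so is $k!\,\mathbb P(|T\cap A|=k)$.
* **(F3)** Obtain $T'$ by deleting a uniform element of $T$ and completing uniformly to a basis. This chain is reversible, and $\operatorname{Var}G\le\frac N2\mathbb E(G(T)-G(T'))^2$ for every function $G$ [ALOV].
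* **(F4)** If one exchange changes $G$ by at most 1, then $\mathbb P(|G-\mathbb EG|\ge t)\le2e^{-ct^2/N}$ [CGM].

By homogeneity, the $N$th root of the polynomial in (F1) is concave. Bound it by its tangent plane at $(1,\dots,1)$. For hypertrees all faces are equally likely, so for $z\ge0$ we obtain
$$\mathbb E\prod_{\sigma\in T}z_\sigma\le(\operatorname{avg}z_\sigma)^N\le\exp\Big(\frac{d+1}n\sum_\sigma(z_\sigma-1)\Big).\tag{2}$$

We also need a fact about volumes. Let $K_\sigma$ be polytopes inside the simplex spanned by $0$ and the unit vectors $\mathbf 1_e$ of $\mathbb R^I$. Then $\operatorname{Vol}(\sum z_\sigma K_\sigma)$ is a homogeneous polynomial of degree $|I|$. Monotonicity of mixed volumes gives:

* **(V)** All its coefficients lie in $[0,1]$. The coefficient of $\prod_{\sigma\in S}z_\sigma$ is 1 if there is a bijection $e:S\to I$ such that each $K_\sigma$ contains the segment $[0,\mathbf 1_{e(\sigma)}]$.

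The connection between such Minkowski sums and matchings is due to Postnikov [Po]; see also Oh [Oh].

## 3. The constant $\alpha$

The function defining $\alpha$ equals $\int_0^1e^{-L(x-1/(d+1))}dx$. It has a unique minimizer $L>0$. The probability density
$$\rho(x)=\frac{Le^{-Lx}}{1-e^{-L}}=\alpha^{-1}e^{-L(x-1/(d+1))}\qquad(0\le x\le1)\tag{3}$$
therefore has mean $1/(d+1)$.

**Proof of the upper bound in Theorem A.** Let $I$ consist of the $N$ ridges avoiding the vertex $n$. A $(d-1)$-cycle is determined by its coordinates in $I$. So the $I\times T$ boundary matrix of a hypertree is nonsingular, and there is a perfect matching between $T$ and $I$ along inclusions.

Put $K_\sigma=\operatorname{conv}(0,\mathbf 1_e:e\in I,\ e\subset\sigma)$. By (V), the number of hypertrees is at most $\operatorname{Vol}(\sum K_\sigma)$. This polytope lies in $\{x\in[0,n]^I:\sum x_e\le M\}$, so its volume is at most
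$$\int_{[0,n]^I}e^{L(M-\sum x_e)/n}dx=(\alpha n)^N.\qquad\square$$

The next lemma is the reason this estimate is sharp.

**Lemma 1.** Let $(u_e)_{e\in E}$ be independent with density $\rho$. There are weights $w_\sigma(e)$, for $e\subset\sigma$, depending only on $(u_{e'})_{e'\subset\sigma}$, such that
$$\sum_{e\subset\sigma}w_\sigma(e)=1,\qquad \mathbb E[w_\sigma(e)\mid u_e]=u_e,\qquad w_\sigma^{\min}:=\min_ew_\sigma(e)\ge c\prod_{e\subset\sigma}u_e(1-u_e).$$

*Proof.* Let $u$ have density $\rho$, and let $X$ have density $g(x)=x^{1/d-1}/d$ on $(0,1]$. Both have mean $1/(d+1)$, so $g-\rho$ changes sign at least twice. Since $\log(g/\rho)$ is strictly convex, the signs are $+,-,+$, and $g-\rho$ is bounded below by a positive constant near both endpoints.

The function $\Psi(t)=\mathbb E(X-t)_+-\mathbb E(u-t)_+$ has $\Psi''=g-\rho$, and both $\Psi$ and $\Psi'$ vanish at 0 and 1. It follows that $\Psi(t)\ge ct^2(1-t)^2$.

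Define $u'$ as follows. With probability $1-\varepsilon$ let $u'=u$. Otherwise let $u'=u/4+3B/4$, where $B$ is Bernoulli with parameter $u$. Then $\mathbb E[u'\mid u]=u$. The variables $u$ and $u/4+3B/4$ have bounded densities on $[0,1]$ and equal means, so
$$\mathbb E(u'-t)_+-\mathbb E(u-t)_+\le C\varepsilon t^2(1-t)^2 .$$
For a small constant $\varepsilon$, therefore, $u'$ is dominated by $X$ in the convex order. By Strassen's theorem [St] there is a coupling with $\mathbb E[X\mid u']=u'$. Composing the two kernels gives $\mathbb E[X\mid u]=u$. Markov's inequality also gives
$$\mathbb P(X>\tfrac12\mid u)\ge\varepsilon u/2,\qquad \mathbb P(X<\tfrac12\mid u)\ge\varepsilon(1-u)/2.$$

Apply this kernel independently to each $u_e$, obtaining $X_e$. Let $w_\sigma(e)$ be the conditional probability, given $u$, that $X_e$ is the largest value on the ridges of $\sigma$. The first and third properties follow. Since $\mathbb P(X\le x)^d=x$, we have $\mathbb E[w_\sigma(e)\mid u_e]=\mathbb E[X_e\mid u_e]=u_e$. $\square$

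Put $b_e=\sum_{\sigma\supset e}w_\sigma(e)$. Given $u_e$, this is a sum of $q$ independent variables in $[0,1]$, each with mean $u_e$.

## 4. Weighted 1-out complexes

Let $\kappa(e,e')\in(0,1]$ be symmetric weights on adjacent ridges, and let $\kappa_\sigma$ be their minimum over pairs in $\sigma$. Call $\kappa$ *admissible* if
$$\operatorname{avg}_\sigma\kappa_\sigma^{-1/18}\le C_0,\tag{4}$$
where $C_0=C_0(d)$ is fixed in Lemma 2.

Put $D_e=\sum_{e'\sim e}\kappa(e,e')$ and fix a ridge $e_0$. Independently, each $e\ne e_0$ chooses $\psi(e)=e'$ with probability $\kappa(e,e')/D_e$. Let $Y$ be the multiset of faces $e\cup\psi(e)$. The model with constant weights was studied in [LP] and [M2].

Call $e$ *weak* if $D_e<n^{0.9}$, and *strong* otherwise. At least half the faces containing a weak ridge have $\kappa_\sigma\le3n^{-0.1}$. By (4), there are $O(mn^{-1/180})$ weak ridges.

The map $\psi$ has at most $mn^{-0.4}$ cycles longer than $n^{0.4}$. The expected number of shorter cycles consisting of strong ridges is at most $mn^{0.4}n^{-0.9}$. So whp $\psi$ has at most $k=O(mn^{-1/180})$ cycles.

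**Lemma 2.** For a suitable $C_0$ the following holds. If a family $\mathcal G$ of multisets satisfies $\mathbb P(Y\in\mathcal G)\ge3/4$ for every admissible $\kappa$, then
$$|\mathcal G|\ge(\alpha n)^m\exp\big(-O(mn^{-1/180}\log n)\big).$$

*Proof.* **A convex function.** For $\theta\in\mathbb R^E$ put
$$\varphi_\sigma(\theta)=\mathbb E\max_{e\subset\sigma}(\theta_e+Z_e),\qquad\varphi=\sum_\sigma\varphi_\sigma,$$
where the $Z_e$ are independent with density $h(t)=(1+|t|)^{-3}$ and distribution function $\Phi$. Then $|\varphi_\sigma-\max_{e\subset\sigma}\theta_e|\le d+1$.

The derivative $\partial_e\varphi_\sigma$ is the probability that $e$ attains the maximum. So the Hessian of $\varphi_\sigma$ is the Laplacian of the complete graph on the ridges of $\sigma$, with weights
$$\kappa(e,e')=\int h(t-\theta_e)h(t-\theta_{e'})\prod_{e''\subset\sigma,\ e''\ne e,e'}\Phi(t-\theta_{e''})\,dt\in(0,1].$$
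Let $o_\sigma$ be the difference between the largest and smallest values of $\theta$ on $\sigma$. Integrating over the unit interval above the largest value gives
$$\kappa_\sigma\ge2^{-d}(2+o_\sigma)^{-6}.\tag{5}$$

**A large set of gradients.** Write $\bar u=\operatorname{avg}u_e$. By Lemma 1 and the inequalities of Hoeffding, Markov and Chebyshev, there is a compact set $U\subset[0,1]^E$ of probability at least $1/2$ on which
$$\max_e|b_e-qu_e|\le n^{2/3},\qquad\operatorname{avg}(w^{\min}_\sigma)^{-1/2}\le C,\qquad\Big|\bar u-\frac1{d+1}\Big|\le m^{-1/2}.$$
By (3), $\operatorname{Vol}U\ge\alpha^me^{-O(\sqrt m)}$.

Let $\varepsilon=n^{-1/4}$, and let $x^0$ be the constant vector with entries $q/(d+1)$. For $u\in U$ put
$$x=x^0+(1-\varepsilon)q(u-\bar u).$$
Let $A$ be the set of these vectors with the coordinate $e_0$ omitted. The map $u\mapsto((u_e-\bar u)_{e\ne e_0},\bar u)$ has Jacobian $1/m$. Hence
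$$\operatorname{Vol}A\ge(\alpha n)^me^{-O(mn^{-1/4})}.$$

We can write $x=\varepsilon x^0+(1-\varepsilon)b+y$, with $\sum y_e=0$ and $\|y\|_\infty\le2n^{2/3}$. Put $\varphi_0(\theta)=\sum_\sigma\max_{e\subset\sigma}\theta_e$. By (1) and the definition of $b$,
$$\varphi_0-\langle x^0,\theta\rangle\ge\sum_\sigma\frac{o_\sigma}{d+1}\ge cn\|\theta-\bar\theta\|_1,\qquad\varphi_0-\langle b,\theta\rangle\ge\sum_\sigma w_\sigma^{\min}o_\sigma.$$
Consequently
$$\varphi_0(\theta)-\langle x,\theta\rangle\ge\|\theta-\bar\theta\|_1+\tfrac12\sum_\sigma w_\sigma^{\min}o_\sigma.\tag{6}$$

From now on set $\theta_{e_0}=0$. The Hessian of $\varphi$ in the other variables is positive definite. By (6), $\varphi-\langle x,\cdot\rangle$ has a unique minimizer $\theta$. Comparison with $\theta=0$ shows that the right side of (6) is $O(M)$ at the minimizer. Thus $\|\theta\|_\infty=O(M)$. Since $o^{1/3}\le wo+w^{-1/2}$ for $w>0$, we also have $\operatorname{avg}o_\sigma^{1/3}\le C$. By (5), the weights at $\theta$ are admissible for a suitable $C_0$.

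Let $\Theta=(\nabla\varphi)^{-1}(A)$ be the set of these minimizers. Change of variables and Hadamard's inequality give
$$\operatorname{Vol}A=\int_\Theta\det\nabla^2\varphi\le\int_\Theta\prod_{e\ne e_0}D_e\le2\int_\Theta{\sum_\psi}'\prod_{e\ne e_0}\kappa(e,\psi(e)).\tag{7}$$
Here the sum runs over maps $\psi$ with $Y\in\mathcal G$ and at most $k$ cycles.

**The contribution of one multiset.** Fix $Y$. Delete one arc from each cycle of $\psi$. There are $n^{O(k)}$ possibilities for the deleted arcs, and their weights are at most 1. Let $J$ consist of their tails and $e_0$. What remains is a spanning forest rooted at $J$, whose multiset $Y'$ of faces is determined.

By the matrix-forest theorem, the total weight of these forests is the coefficient of $z^{Y'}$ in
$$\det\nabla^2_{E\setminus J}\Big(\sum_\sigma z_\sigma\varphi_\sigma\Big).$$
Fix $\theta_J$ and $z>0$. Let $K_\sigma$ be the projection of $\operatorname{conv}(\mathbf 1_e:e\subset\sigma)$ to $\mathbb R^{E\setminus J}$. The function $\sum z_\sigma\varphi_\sigma$ has positive definite Hessian, and it differs by a bounded amount from the support function of $\sum z_\sigma K_\sigma$. So its gradient is a diffeomorphism onto the interior of that polytope. The determinant therefore integrates over $\mathbb R^{E\setminus J}$ to $\operatorname{Vol}(\sum z_\sigma K_\sigma)$.

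Comparing coefficients and using (V), the coefficient of $z^{Y'}$ has integral at most 1. Integrating over $\theta_J$, whose coordinates are $O(M)$, costs a further factor $n^{O(k)}$. Thus each $Y$ contributes at most $n^{O(k)}$ to (7). $\square$

Fix an integer $a\ge2$. For $f:E\to\mathbb Z/a$ define
$$\chi(t)=e^{2\pi it/a},\qquad\beta(f)=\operatorname{avg}_\sigma\chi(\delta f(\sigma)),$$
where the average is over all $M$ faces. Call $f$ a *$\gamma$-cocycle* of $Y$ if $\delta f\ne0$ on at most $\gamma m$ members of $Y$.

**Lemma 3.** Let $n^{-1/200}\le\gamma=\gamma(n)\le1$. Uniformly over admissible $\kappa$, whp:

1. $Y$ has at most $e^{O(\sqrt\gamma m)}$ $\gamma$-cocycles.
2. Each of them satisfies $|\beta(f)|\le C\gamma^{1/144}$ or $\operatorname{Re}\beta(f)\ge1-C\gamma^{1/144}$.
3. $Y$ has at least $e^{-d}m/2$ leaves.

*Proof.* For $e\subset\sigma$, let $f^\sigma(e)$ be the value at $e$ that makes $\delta f(\sigma)=0$ when the other values of $f$ are kept. Let $\mu_e^f$ be the law of $f^\sigma(e)$ when $e$ chooses $\sigma$ by the rule above. We use the same formula for $e_0$.

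**A net.** Sample $\lceil\sqrt n\rceil$ independent uniform vertices. Estimate $\mu_e^f(t)$ by the sample average of
$$n\,\mathbb P(e\text{ chooses }e\cup v)\,\mathbf 1[f^{e\cup v}(e)=t],$$
read as zero if $v\in e$. This estimate is unbiased. For strong $e$ its standard deviation is $O(n^{-0.15})$. Let $\nu_e$ be a probability vector nearest to the estimate in $\ell^1$. For some sample we then have
$$\operatorname{avg}_e\|\nu_e-\mu_e^f\|_1=O(n^{-1/180})\le\gamma.\tag{8}$$
Fix such a $\nu=\nu(f)$ for every $f$. It depends only on the sample and on the values of $f$ on ridges meeting the sample. So only $e^{O(m/\sqrt n)}$ different $\nu$ occur.

Let $\tilde\nu$ be the product measure with marginals $(\nu_e+\sqrt\gamma)/(1+a\sqrt\gamma)$. Apply Markov's inequality to $\gamma$ raised to the number of violated faces, and then use (8):
$$\mathbb P(f\text{ is a }\gamma\text{-cocycle})\le\gamma^{-\gamma m-1}\prod_e\big(\mu_e^f(f(e))+\sqrt\gamma\big)\le e^{O(\sqrt\gamma m)}\tilde\nu(f).\tag{9}$$
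Summing over $f$ and $\nu$ proves part 1.

**Stability.** For a given $\nu$, write $\mathbb E_{\tilde\nu}\chi(f(e))=y_e\zeta_e$ with $y_e\in[0,1]$ and $|\zeta_e|=1$. Put $y_\sigma=\prod_{e\subset\sigma}y_e$ and $\zeta_\sigma=\prod_{e\subset\sigma}\zeta_e^{[\sigma:e]}$. Then $\mathbb E_{\tilde\nu}\beta=\operatorname{avg}y_\sigma\zeta_\sigma$. Define
$$Q(f)=\operatorname{avg}_\sigma\sum_{e\ne e'\subset\sigma}\kappa(e,e')\operatorname{Re}\big(\bar\zeta_e\,\chi(f^\sigma(e))\big),$$
where the sum is over ordered pairs.

Changing one value of $f$ changes $\beta$ and $Q$ by $O(1/m)$. By the bounded differences inequality, both lie within $O(\gamma^{1/4})$ of their $\tilde\nu$-means outside a set of $\tilde\nu$-measure $e^{-C\sqrt\gamma m}$, where $C$ is any prescribed constant. By (9), whp every $\gamma$-cocycle $f$ satisfies these two estimates for $\nu=\nu(f)$. Fix such an $f$.

By (8) and the symmetry of $\kappa$,
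$$Q(f)=\frac1M\sum_eD_ey_e+O(\sqrt\gamma)=\operatorname{avg}_\sigma\sum_{e\ne e'\subset\sigma}\kappa(e,e')y_{e'}+O(\sqrt\gamma).$$
Subtracting $\mathbb E_{\tilde\nu}Q$ gives
$$\operatorname{avg}_\sigma\sum_{e\ne e'\subset\sigma}\kappa(e,e')\Big[y_{e'}-\operatorname{Re}\zeta_\sigma\prod_{e''\subset\sigma,\ e''\ne e}y_{e''}\Big]=O(\gamma^{1/4}).$$
For any third ridge $e''$ of $\sigma$, the bracket is at least $y_{e'}(1-y_{e''})+y_\sigma(1-\operatorname{Re}\zeta_\sigma)$. A third ridge exists because $d\ge2$. By (4), only an $O(\gamma^{1/144})$ fraction of faces have $\kappa_\sigma<\gamma^{1/8}$. Hence
$$\operatorname{avg}_{e\sim e'}y_e(1-y_{e'})+\operatorname{avg}_\sigma y_\sigma(1-\operatorname{Re}\zeta_\sigma)=O(\gamma^{1/144}).\tag{10}$$

Apply (1) to independent Bernoulli variables with means $y_e$, and take expectations. This gives $\bar y(1-\bar y)=O(\gamma^{1/144})$. If $\bar y\le1/2$, then $\operatorname{avg}y_\sigma\le\bar y=O(\gamma^{1/144})$, and the first alternative in part 2 holds. Otherwise $\operatorname{avg}y_\sigma=1-O(\gamma^{1/144})$, and (10) gives the second.

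**Leaves.** Let $I_e$ be the expected number of strong ridges other than $e$ that choose a face containing $e$. Then $\operatorname{avg}I_e\le d$. The probability that none does is at least $e^{-(1+o(1))I_e}$. By Jensen's inequality and bounded differences, whp this happens for at least $(e^{-d}-o(1))m$ ridges. All but $o(m)$ of these are leaves. $\square$

## 5. Theorems A and B, and a dichotomy

**Proof of the lower bound in Theorem A.** Only the characteristic of $K$ matters, and a hypertree over $\mathbb F_p$ is also one over $\mathbb Q$. So let $K=\mathbb F_p$.

Fix also a modulus $a$, for later use. Let $\mathcal G$ consist of the multisets that satisfy part 1 of Lemma 3 modulo $p$ with $\gamma=n^{-1/200}$, part 2 modulo $a$ with $\gamma=n^{-1/1000}$, and part 3. Lemma 2 applies to $\mathcal G$.

Every $Y\in\mathcal G$ has rank $m-O(mn^{-1/400})$ over $\mathbb F_p$. Extend a maximal independent subset of $Y$ to a hypertree $T_Y$ over $\mathbb F_p$. It differs from $Y$ in $O(mn^{-1/400})$ faces, so each hypertree arises from at most $n^{O(mn^{-1/400})}$ multisets. The family $\mathcal H=\{T_Y:Y\in\mathcal G\}$ therefore has
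$$|\mathcal H|\ge(\alpha n)^N\exp\big(-O(mn^{-1/400}\log n)\big).\qquad\square$$

From now on $T$ is a uniform hypertree and $\xi=10^{-6}$.

**Proposition 4.** Fix $a\ge2$. Whp $T$ has at least $e^{-d}m/3$ leaves. Moreover, whp every $f:E\to\mathbb Z/a$ with $\delta f\ne0$ on at most $n$ faces of $T$ satisfies
$$|\beta(f)|\le n^{-\xi}\qquad\text{or}\qquad|\operatorname{supp}\delta f|\le n^{-\xi}M.$$

*Proof.* Let $G(T)=\min_{T'\in\mathcal H}|T\setminus T'|$. By the upper bound in Theorem A,
$$\mathbb P(G=0)\ge\exp\big(-O(mn^{-1/400}\log n)\big).$$
By (F4), whp $G=O(mn^{-1/800}\log n)$. Then $T$ differs from some $Y\in\mathcal G$ in $o(mn^{-1/1000})$ faces, and parts 2 and 3 of Lemma 3 apply. Finally, $1-\operatorname{Re}\beta(f)\ge c|\operatorname{supp}\delta f|/M$. $\square$

**Proof of Theorem B.** Fix a collapse of a hypertree. Declare the $m-N=dm/n$ undeleted ridges *burnt*. Repeatedly test the first untested face of the complete complex that has exactly one unburnt ridge $e$. If the face belongs to the hypertree, burn $e$. Otherwise record a failure at $e$.

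Reversing the collapse shows that every ridge is eventually burnt. So all $N$ faces of the hypertree are found. Let $x_e\in\{0,\dots,q-1\}$ count the failures at $e$. The initial burnt set and $x$ determine the process, and hence the hypertree.

For $F\subset E$, let $i(F)$ count the faces with all their ridges in $F$. We have $\sum_ex_e\le M$. If $F$ consists of the first $\lfloor m/2\rfloor$ burnt ridges, then $\sum_{e\in F}x_e\le i(F)$. So every $u\in(x+[0,1)^E)/q$ satisfies
$$\sum_{e\in F}qu_e\le i(F)+m\quad\text{for some }F\text{ of size }\lfloor m/2\rfloor.\tag{11}$$
By (3), the product density at such a $u$ is at least $\alpha^{-m}e^{-O(m/n)}$.

We claim that (11) has probability $e^{-\Omega(m)}$ when the $u_e$ are independent with density $\rho$. By (1), for every such $F$ at least $M/(3d)$ faces have ridges both inside and outside $F$. Outside probability $e^{-\Omega(m)}$, all but a small constant fraction of the $u_e$ are bounded away from 0 and 1. Lemma 1 then gives $\sum_{e\in F}b_e\ge i(F)+cM$ for all such $F$.

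The sum $\sum_e|b_e-qu_e|$ has mean $O(m\sqrt n)$, and one coordinate changes it by $O(n)$. So it is at most $cM/2$ outside probability $e^{-\Omega(m)}$. This proves the claim.

The number of collapsible hypertrees is thus at most $n^{O(m/n)}(\alpha q)^me^{-\Omega(m)}$. Now apply Theorem A. $\square$

## 6. Local properties in dimension two

From now on $d=2$, and ridges are called edges. In a hypertree every rational 1-cocycle is a coboundary. Hence every edge has positive degree and every vertex link is connected. A set of faces is *connected* if it is connected through shared edges.

Taking $z_\sigma=n/3$ on a set $R$ and $z_\sigma=1$ elsewhere in (2) gives
$$\mathbb P(R\subset T)\le(3e/n)^{|R|}.\tag{12}$$

**Lemma 5.** The probability $\lambda_n$ that a given edge is a leaf satisfies $c\le\lambda_n\le0.179$. Moreover, whp $T$ is *typical*, meaning that:

1. Every edge has degree at most $\log n$, and every vertex lies in $(3/2+o(1))n$ faces.
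2. Every vertex lies in $(\lambda_n+o(1))n$ leaves.
3. Any disjoint vertex sets $A,B$ are joined by $\lambda_n|A||B|+O(n^{7/4})$ leaves.

*Proof.* The lower bound on $\lambda_n$ follows from Proposition 4.

Let $(p_k)_{k\ge1}$ be the law of an edge degree. Its mean is $3-6/n$. Let $(r_k)$ be the Poisson law with parameter $2.82$, conditioned to be positive. Its mean is less than $2.999$, and $r_1<0.179$. By (F2), $p_k/r_k$ is log-concave without internal zeros. If $p_1>r_1$, then $\{k:p_k>r_k\}$ is an initial interval. The mean of $(p_k)$ is then at most that of $(r_k)$, a contradiction.

Part 1 follows from the Poisson Chernoff bounds implied by (2). Part 3 follows from (F4) and a union bound over $A,B$.

For part 2, let $W$ be the centered number of leaves at $v$, and let $D$ be the number of faces at $v$. By (2), $\mathbb ED^2=O(n^2)$. An exchange changes $W$ by at most 4, and only if one of its two faces contains $v$. By reversibility, at the cost of a factor 2 in (F3) we may count only exchanges that delete a face at $v$. Applying (F3) to $W$ and $W^2$ gives
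$$\mathbb EW^2=O(n),\qquad\operatorname{Var}(W^2)\le C\,\mathbb E[D(1+W^2)]\le Cn\big(1+\sqrt{\mathbb EW^4}\big).$$
So $\mathbb EW^4=O(n^2)$ and $\mathbb P(|W|>n^{0.9})=o(1/n)$. $\square$

A *core* is a nonempty set of faces in which no edge has degree one. The support of a nonzero 2-cycle modulo $p$ is a core. The next lemma is an analogue of a result of [ALŁM] for independent faces.

**Lemma 6.** There is $c_0>0$ such that for every fixed $k$, whp the union of $T$ and $k$ independent uniform faces contains no core with fewer than $c_0N$ faces.

*Proof.* By (12), a given set of $t$ faces is present with probability at most $(9/n)^t$. It suffices to consider connected cores.

The adjacency graph on the $t$ faces of a connected core has minimum degree at least 3. Such a graph has a spanning tree with at least $t/4$ end-vertices [KW]. Mark these independently with probability $1/2$. In expectation, at least $t/64$ marked faces have all their edges in unmarked faces. So we can delete $j=\lceil t/64\rceil$ faces and leave a connected set with the same edges.

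There are at most $n^2(Cn)^{t-j}$ choices for that connected set. Its graph has $O(t^{3/2})$ triangles, which leaves at most $(C\sqrt t)^j$ choices for the deleted faces. The expected number of connected cores of size $t$ is therefore at most $n^2(C\sqrt t/n)^{t/64}$. For small $c_0$, the sum over $200\le t\le c_0N$ is $o(1)$.

Now let $t<200$. Every vertex of a core lies in at least three faces. So a connected core has fewer than $t$ vertices, unless it is the boundary of a tetrahedron. The first case has probability $O(1/n)$. In the second case one of the added faces must be used, and the probability is $O(n^4n^{-3}n^{-3})$. $\square$

## 7. No small cocycles at odd primes

**Proposition 7.** Let $p$ be odd. Whp there is no $f:E\to\mathbb F_p$ such that $\delta f$ vanishes on $T$ and $0<|\operatorname{supp}\delta f|\le n^{-\xi}M$.

Oddness enters only through the following lemma.

**Lemma 8.** Let $R$ be a connected set of $t$ faces with at least $t$ vertices, and let $F$ be a set of its edges. The space of cochains supported on $F$ with $\delta f=0$ on $R$ has the same dimension over $\mathbb Q$ as over $\mathbb F_p$, for odd $p$.

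*Proof.* Build $R$ face by face along shared edges, but use a new vertex at every step. This gives a contractible complex with $t+2$ vertices that maps onto $R$. Our cochains correspond to potentials $u$ on its vertices, modulo constants, subject to two kinds of equation:

* $u(x)=u(y)$, if the edge $xy$ maps outside $F$;
* $u(x)-u(y)=u(x')-u(y')$, if the oriented edges $xy$ and $x'y'$ have the same image.

An equation of the second kind simply equates two variables, unless $x\ne x'$ and $y\ne y'$. In that case the vertex count forces $\{x,x'\}$ and $\{y,y'\}$ to be the only nontrivial fibers. So all such equations are among
$$u(x)-u(x')=\pm\big(u(y)-u(y')\big).$$
If both signs occur, then over either field the pair is equivalent to $u(x)=u(x')$ and $u(y)=u(y')$. Otherwise, after we identify equal variables, at most one equation remains. Its coefficients lie in $\{0,\pm1,\pm2\}$, so it has the same rank over both fields. $\square$

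**Proof of Proposition 7.** Put $\eta=n^{-\xi/5}$. For each typical $T$ that admits such an $f$, fix one with smallest support. We also fix, once and for all, the choices made in Step 1.

**Step 1: structure.** For any vertex $v$, the cochain $xy\mapsto\delta f(vxy)$ differs from $f$ by a coboundary. Averaging over $v$ gives $|\operatorname{supp}f|\le\eta^5n^2$. Let $H$ be the set of vertices with degree at least $\eta n$ in $\operatorname{supp}f$. Then $|H|\le2\eta^4n$.

For $v\in H$, partition the other vertices $x$ according to whether $f(vx)=0$. Call the smaller part $A_v$ and the other part $B_v$. By minimality, 0 is a most frequent value of $f(vx)$. Thus
$$a_v:=|A_v|/n\in[\eta,1/2].$$
Put $b_v=1-a_v$. A face $vxy$ is *crossing* if $v\in H$, $x\in A_v\setminus H$ and $y\in B_v\setminus H$. Every crossing face of $T$ has $f(xy)\ne0$.

Take the edges of $\operatorname{supp}f$ that avoid $H$, and join two of them if they lie in a common face of $T$. For a component $F$, let $R$ be the set of faces of $T$ containing an edge of $F$. A face of $R$ that meets $H$ is called *terminal*; it has exactly one edge in $F$. Every other face of $R$ has at least two edges in $F$.

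If $H$ is empty, select one component and root it at any of its edges. Otherwise select all components that have a crossing face, and root each at the $F$-edge of such a face.

**Step 2: switching.** Process the faces $\sigma$ of the selected components in a fixed order. For any vertex $x\notin\sigma$, the boundary of $\sigma$ is a signed sum of the boundaries of the other three faces of $\sigma\cup x$. So one of these three can replace $\sigma$ in the current hypertree. Make the first such replacement and call the new face $\sigma'$. Call the edge $\sigma\cap\sigma'$ the *base* of $\sigma$.

We allow only vertices $x$ such that:

* $x\notin H$, and no edge of a selected component joins $x$ to $\sigma$;
* $x$ has been used fewer than $n$ times so far;
* all edges from $x$ to $\sigma$ currently have degree less than $\log n$.

There are $o(n^2)$ steps, and every vertex always lies in at most $3n$ faces. So each step has at least $n'=(1-o(1))n$ allowed choices.

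Let $T'$ be the resulting hypertree. Its edge degrees are at most $\log n+1$. Any new leaf is an edge of a removed face, and each vertex outside $H$ lies in at most $\eta n\log n$ removed faces. Lemma 5 therefore gives:

$(*)$ In $T'$, each vertex outside $H$ lies in at most $0.18n$ leaves. For $v\in H$, at most $0.18a_vb_vn^2$ leaves join $A_v\setminus H$ to $B_v\setminus H$.

The *record* of a component consists of its root, $F$, $R$, and the map $\sigma\mapsto\sigma'$. Its *mass* is $(n')^{-|R|}$. Together, $T'$ and the set of records determine $T$ and all the chosen vertices. Thus, for each $T$, the sum over all outcomes of the product of the masses is at least 1.

**Step 3: counting records.** Fix $H$, the partitions, $T'$ and a root. Consider a record with $|F|=s$ and $|R|=t$. Explore it from the root, processing the known edges of $F$ in order of discovery. At an edge $e$, reveal all unrevealed faces $e\cup x$ of $R$, and which of their edges lie in $F$.

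We call certain nonterminal faces *closing*:

* If $s\le\log^2n$, a face is closing when $x$ is an endpoint of a known edge. Put $\omega=(\log^2n)/n$.
* If $s>\log^2n$, a face is closing when another of its edges is already known. Put $\omega=\eta$.

In either case, at most $2\omega n$ faces could be closing at any step.

Let $t_0$ count the terminal faces, $t_1$ the closing faces, and $t_2$ the nonclosing faces with three edges in $F$. Counting newly found edges gives
$$(t-s)+t_2\le k:=t_0+t_1-1.\tag{13}$$
The $T'$-degree of $e\in F$ is the number of faces of $R$ with base $e$, and it is positive. Hence $t\ge s$, and at most $t-s$ edges of $F$ are not leaves of $T'$. Call a face *exceptional* if its base is not a $T'$-leaf in $F$. There are at most $2k$ exceptional faces.

Call a face *regular* if it is nonclosing, has exactly two edges in $F$, and its newly found edge is a $T'$-leaf. By (13), at most $2k+1$ faces are not regular.

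Assign weights to the possible faces at each step as follows.

| Type | Weight |
|---|---|
| regular | $1/(0.36n)$ |
| closing | $1/(\omega n\log n)$ |
| terminal | $1/(\lvert H\rvert\log n)$ |
| any other | $1/(n\log n)$ |

By $(*)$, the weights of all options at one step sum to at most $1+o(1)$. Weight a set of options by the product of its weights. Then all sets of options at one step have total weight at most $e^{1+o(1)}$. So all pairs $(F,R)$ with $|F|=s$ have total weight at most $e^{(1+o(1))s}$. The number of pairs with given $s,t,t_0,t_1$ is therefore at most
$$e^{(1+o(1))s}\,0.36^{s-2k-1}\,n^t(\log n)^{2k+1}\,\omega^{t_1}(|H|/n)^{t_0}.$$

It remains to count the maps $\sigma\mapsto\sigma'$. The exceptional faces and their replacements can be chosen in at most
$$\sum_{i\le2k}\binom ti(4\log n)^i\le(4\log^2n)^{2k}e^{t/\log n}$$
ways. The rest of the map is determined by a perfect matching between the other faces and the leaves in $F$. The incidence graph of $(F,R)$ has cycle rank at most $2t_1$, so there are at most $4^{t_1}$ such matchings.

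Now sum over $s\le t\le s+k$, and use $0.36e<0.98$. With $\ell=(\log n)^C$, the records with a given root and given $s,t_0,t_1$ have total mass at most
$$0.99^s(\ell\omega)^{t_1}(\ell|H|/n)^{t_0}.\tag{14}$$

**Step 4: $H$ is empty.** The restriction of $f$ to $F$ is a nonzero cocycle modulo $p$. There is no nonzero rational cochain supported on $F$ whose coboundary vanishes on $R$. Indeed, it would be a cocycle of $T$, hence a coboundary. Its support would then contain a complete cut, and so a vertex of degree at least $n/2$.

By Lemma 8, $R$ has fewer than $t$ vertices. If $s\le\log^2n$, its number of vertices is $t-t_1+2$, so $t_1\ge3$.

Sum (14) over roots and over $T'$, and divide by the number of hypertrees. The probability of this case is at most
$$Cn^2\Big[\big(\ell\log^2n/n\big)^3+0.99^{\log^2n}\Big]=o(1).$$

**Step 5: $H$ is nonempty.** Fix $H$ and the partitions. Call a record *simple* if $t_0=1$ and $t_1=0$. Then $k=0$, so all edges of $F$ are $T'$-leaves. The record is determined by its crossing face and a rooted tree in the line graph of the leaves avoiding $H$.

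That line graph has maximum degree at most $0.36n$. By Cayley's formula, it has at most $(0.36n)^{s-1}s^{s-1}/s!$ subtrees with $s$ nodes and a given root. So the simple records with terminal face at $v$ have total mass at most
$$\frac{a_vb_vn}2\sum_{s\ge1}\frac{s^{s-1}}{s!}\Big(\frac{0.36n}{n'}\Big)^s\le0.425\,a_vb_vn.$$
Here we used $\sum_s s^{s-1}(\tau e^{-\tau})^s/s!=\tau$ at $\tau=0.85$, where $\tau e^{-\tau}>0.363$.

Define the *tilted mass* of a record as follows. For a simple record at $v$, multiply its mass by $1/b_v$. For any other record, multiply its mass by $(100/\eta)^{t_0}$.

Put $u=100\ell|H|/(\eta n)=O(\ell\eta^3)$. Nonsimple records have $t_0\ge1$ and $t_0+t_1\ge2$. By (14), their total tilted mass is
$$O\big(n^2u\,(u+\ell\log^2n/n)\big)=o(\eta n|H|).$$
Hence, for each $T'$, the sum over sets of records of the product of their tilted masses is at most
$$\exp\Big((0.425+o(1))\sum_{v\in H}a_vn\Big).\tag{15}$$

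Next define weights $z_\sigma$. For a face $vxy$ whose only vertex in $H$ is $v$, let $z_{vxy}$ be $1/a_v$ if $x,y\in A_v$, be $1/b_v$ if $x,y\in B_v$, and be $1/100$ if the face is crossing. All other faces have weight 1. Put $Z(T')=\prod_{\sigma\in T'}z_\sigma$. By (2), the average of $Z$ over all hypertrees is at most
$$\exp\Big(\sum_v\big(\tfrac32+\tfrac32-2.97+o(1)\big)a_vb_vn\Big)\le\exp\Big((0.03+o(1))\sum_va_vn\Big).\tag{16}$$

We now bound $Z(T')$ from below for an outcome of the switching. Fix $v\in H$ and write $a=a_v$, $b=b_v$. Let $i$ and $j$ count the terminal faces at $v$ in simple and nonsimple records, respectively.

At $v$, the switching removes $i+j$ faces, including all crossing faces. It adds at most $j$ faces, because simple records have no exceptional faces. At most $|H|\log n$ edges of the link meet $H$. Among the other edges of the new link, let $X$ lie inside $A_v$, let $X'$ lie inside $B_v$, and let $X''$ cross. Then
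$$X''\le j,\qquad X+X'\ge(\tfrac32-o(1))n-i-j,\qquad X\ge an-j-|H|\log n.$$
The last inequality holds because the link is connected, so at least $|A_v|$ of its edges meet $A_v$. Since $|H|\log^2n=o(an)$, the factor of $Z(T')$ at $v$ is
$$(b/a)^Xb^{-X-X'}100^{-X''}\ge(b/a)^{an}\,b^{-3n/2}\,b^{\,i}(\eta/100)^je^{-o(an)}.$$

The tilts cancel the factor $b^i(\eta/100)^j$. Combining this with Step 2, (15) and (16), the probability of the given $H$ and partitions is at most
$$\prod_{v\in H}(a_v/b_v)^{a_vn}\,b_v^{3n/2}\,e^{(0.455+o(1))a_vn}.$$
There are at most $a^{-an}b^{-bn}$ sets of size $an$. Summing over them turns the factor at $v$ into
$$b^{n/2}e^{(0.455+o(1))an}\le e^{-0.04\eta n}.$$
Finally, summing over the sizes and over $H$ gives $\sum_{h\ge1}(n^2e^{-0.04\eta n})^h=o(1)$. $\square$

## 8. Proof of Theorem C for odd $p$

Fix $a=p^\nu$ with $p^{\nu-1}B=0$. A finite abelian group $G$ has $G_p\cong B$ exactly when $G\otimes\mathbb Z/a\cong B$. Fix also a large integer $k$.

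Let $\Lambda\cong\mathbb Z^N$ be the lattice of 1-cycles. For a set $S$ of faces, put $H(S)=\Lambda/\langle\partial\sigma:\sigma\in S\rangle$. Let $r(S)$ be the dimension of the space of 2-cycles of $S$ modulo $p$.

Every homomorphism $g:\Lambda\to\mathbb Z/a$ comes from a cochain $f$, and we write $g(\sigma)=\delta f(\sigma)$. Call $g:\Lambda\to\mathbb F_p$ *thin* if it is nonzero on at least one and at most $n^{-\xi}M$ faces. Call $S$ *clean* if no thin $g$ vanishes on it. Supersets of clean sets are clean.

By Propositions 4 and 7 and Lemma 6, whp $T$ is *good* in the following sense:

* $T$ is clean and satisfies the dichotomy of Proposition 4 modulo $a$.
* With probability at least $1/2$, adding $k+1$ uniform faces to $T$ gives $N+k+1$ distinct faces containing no core smaller than $c_0N$.

Suppose $T$ is good, $S\subset T$ is clean, and $|T\setminus S|\le k$. Then
$$|\operatorname{avg}_\sigma\chi(g(\sigma))|\le n^{-\xi}\quad\text{for every nonzero }g:H(S)\to\mathbb Z/a.\tag{17}$$
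Otherwise, by the dichotomy, a multiple of $g$ of order $p$ would be thin.

**Step 1: $r(T)$ is tight.** Let $T$ be good with $r(T)\ge J\ge1$. At least $c_0N$ faces $\sigma$ lie in the support of a cycle modulo $p$. For each of them, $S=T-\sigma$ has the same span as $T$ modulo $p$. So $S$ is clean and $\dim H(S)\otimes\mathbb F_p\ge J$. Let $\mathcal S$ be the family of all sets $S$ obtained in this way.

By (17) and Fourier inversion, at most $(p^{-J}+n^{-\xi})M$ faces lie in the span of $S$ modulo $p$. Hence
$$c_0N\cdot\#\{\text{good }T:r(T)\ge J\}\le|\mathcal S|(p^{-J}+n^{-\xi})M.$$
Reduce a surjection $H(S)\to\mathbb Z$ modulo $p$ and apply (17) again. This shows that at least $M/2$ faces complete $S$ to a hypertree. So $|\mathcal S|M/2$ is at most $N$ times the number of hypertrees. Therefore
$$\mathbb P(r(T)\ge J)\le2p^{-J}/c_0+o(1).\tag{18}$$

**Step 2: deleting faces.** Choose distinct uniform faces $\sigma_1,\dots,\sigma_k$ of $T$, and put $S_0=T$. If $S_{i-1}-\sigma_i$ is clean, *accept* $i$ and let $S_i=S_{i-1}-\sigma_i$. Otherwise let $S_i=S_{i-1}$. Let $I$ be the set of accepted indices, and put $S=S_k$.

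Assume that $T$ is good. If $r(S_{i-1})>0$, then with conditional probability at least $c_0/2$ the face $\sigma_i$ lies in the support of a cycle of $S_{i-1}$ modulo $p$. In that case $i$ is accepted and $r$ drops by one.

We claim that every step is accepted with conditional probability at least $c_0/2$, even when $r(S_{i-1})=0$. For each $\sigma\in S_{i-1}$ that would be rejected, choose a thin $g_\sigma$ vanishing on $S_{i-1}-\sigma$. Since $S_{i-1}$ is clean, $g_\sigma(\sigma)\ne0$.

Add $k+1$ uniform faces. In expectation, only $o(N)$ of the $g_\sigma$ are nonzero on an added face. So we can choose the added faces to satisfy both this bound and the conclusion in the definition of goodness. Together with $S_{i-1}$ they form more than $N$ faces, so they carry a cycle modulo $p$. Its support has at least $c_0N$ faces.

If a rejected $\sigma$ lies in this support, then $g_\sigma$ must be nonzero on an added face. So at least $(c_0-o(1))N$ faces would be accepted, which proves the claim.

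Together with (18), this shows the following. For any $j_0$, the probability that
$$S\text{ is clean and satisfies (17)},\qquad r(S)=0,\qquad|I|\ge j_0\tag{19}$$
tends to 1 when first $n\to\infty$ and then $k\to\infty$.

**Step 3: resampling.** Condition on $S$, $I$ and the rejected faces $(\sigma_i)_{i\notin I}$. Suppose that (19) holds; this depends only on the conditioned data. Put $j=|I|$. The tuple $(\sigma_i)_{i\in I}$ is uniform on the set $\Omega$ of tuples that complete $S$ to a hypertree and reproduce the same decisions.

The group $H(S)$ has rank $j$. It has no $p$-torsion, because $r(S)=0$. So $H(S)\otimes\mathbb Z/a\cong(\mathbb Z/a)^j$. By (17), the images of $j$ independent uniform faces form a matrix within $o(1)$, in total variation, of a uniform $j\times j$ matrix over $\mathbb Z/a$.

Such an independent tuple lies in $\Omega$ with probability at least $1-2/a-o(1)$, for the following two reasons.

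* If the tuple does not complete $S$ to a hypertree, the cokernel of the matrix surjects onto $\mathbb Z/a$. There are then at least $a/2$ such surjections. For a uniform matrix, their expected number is at most 1.
* Accepted indices remain accepted, because supersets of $S$ are clean. For each rejected $i$, fix a thin $g_i$ vanishing on $S-\sigma_i$. With probability $1-o(1)$ the new faces avoid the supports of all the $g_i$. In that case the rejected indices remain rejected.

Conditionally, then, $H(T)\otimes\mathbb Z/a$ is within $2/a+o(1)$ of the cokernel of a uniform $j\times j$ matrix over $\mathbb Z/a$. By Friedman and Washington [FW], the probability that this cokernel is isomorphic to $B$ tends to $|\mathrm{Aut}\,B|^{-1}\prod_i(1-p^{-i})$ as $j\to\infty$. Let $n$, $k$, $j_0$ and $\nu$ tend to infinity, in that order. $\square$

## 9. Failure at $p=2$

We adapt the Möbius strip obstruction of Mészáros [M1]. The *strip* of a 5-cycle $v_1\dots v_5$ consists of the five faces $v_{i-1}v_iv_{i+1}$. Call the cycle *special* if the faces of $T$ containing one of its edges are exactly those of its strip.

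The indicator of a special cycle is a cocycle modulo 2. Fix $h$, and let $X$ count the families of $h$ vertex-disjoint special cycles. Nonzero coboundaries have at least $n-1$ edges. So for large $n$, $X>0$ implies $\dim H_1(T;\mathbb F_2)\ge h$.

By Lemma 5, the graph of leaves of a typical hypertree is quasirandom with density $\lambda_n\ge c$. It therefore contains $(1+o(1))(\lambda_n^5n^5/10)^h/h!$ families of $h$ disjoint 5-cycles. No face contains two leaves, because links are connected.

Given such a family, replace the $5h$ faces containing its edges by its strips. The result is a hypertree. Indeed, the retained faces avoid the edges of the cycles, and the incidence matrix of each strip with its cycle has determinant $\pm2$. Each resulting pair of a hypertree and a family arises at most $n^{5h}$ times. Hence $\mathbb EX\ge c^h/h!$ for large $n$.

Every vertex of a strip lies in three of its faces. So the strips of two families share at least as many vertices as faces. At most $(Ch)^{5h}n^{10h-i}$ pairs of families share exactly $i$ vertices. By (12), each such pair is special with probability at most $9^{10h}n^{-10h+i}$. Thus $\mathbb EX^2\le(Ch)^{5h}$, and the Cauchy–Schwarz inequality gives
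$$\liminf_{n\to\infty}\mathbb P\big(\dim H_1(T;\mathbb F_2)\ge h\big)\ge(Ch)^{-7h}.$$
Under the Cohen–Lenstra distribution, the probability of rank at least $h$ is $O(2^{-h^2})$ (see [W]). This is smaller for large $h$, which completes the proof of Theorem C. $\square$
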